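\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}

\DeclareMathOperator{\rt}{\mathbf{RT}}
\DeclareMathOperator{\dist}{dist}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ee}{\mathbf{e}}

\begin{document}

\title{On Ramsey-Tur\'an densities beyond the Bollob\'as-Erd\H{o}s graph}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\theta_t(K_s)n^2$ be the asymptotic maximum number of edges in an $n$-vertex $K_s$-free graph whose $K_t$-free induced subgraphs all have $o(n)$ vertices. Balogh and Lenz showed that $\theta_t(K_{t+\ell})>0$ for $2\le \ell\le t$, and Liu, Reiher, Sharifzadeh, and Staden proved that $\theta_t(K_{t+\ell})\ge(\ell-1)/(4t)$ when $\ell\le t/2+1$. We prove this bound in the whole range $2\le\ell\le t$. Together with a new upper bound, this determines $\theta_t(K_s)$ for every $s$ when $t\le 6$, and for every $t$ when $s\equiv 0,1,2,3\pmod t$. In particular, $\theta_3(K_6)=1/6$. We also determine $\theta_t(K_{t+\ell})$ for each fixed $\ell$ and all large $t$, and we find its asymptotic value as $\ell\to\infty$, uniformly in $t$.
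\end{abstract}

\section{Introduction}

The \textbf{$K_t$-independence number} $\alpha_t(G)$ is the largest order of a $K_t$-free induced subgraph of $G$. Write $\rt_t(n,K_s,m)$ for the largest size of a $K_s$-free graph $G$ on $n$ vertices with $\alpha_t(G)\le m$, and put
\[
\theta_t(K_s)=\lim_{\epsilon\to0}\lim_{n\to\infty}\frac{\rt_t(n,K_s,\epsilon n)}{n^2}.
\]
(The density $\varrho_t(s)$ of \cite{BBL,LRSS} is $2\theta_t(K_s)$.) For $t=2$ these numbers were found by Erd\H{o}s and S\'os~\cite{ES}, Szemer\'edi~\cite{Sz}, Bollob\'as and Erd\H{o}s~\cite{BE}, and Erd\H{o}s, Hajnal, S\'os, and Szemer\'edi~\cite{EHSS}. The decisive example is the Bollob\'as-Erd\H{o}s graph, a $K_4$-free graph with small independence number and density $1/2$ between its two classes.

For general $t$, Erd\H{o}s, Hajnal, Simonovits, S\'os, and Szemer\'edi~\cite{EHSSS} showed that the limit exists and that
\begin{equation}\label{eq:old}
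\theta_t(K_s)\le\frac12\left(1-\frac{t}{s-1}\right),
\end{equation}
with equality when $s\equiv1\pmod t$. For $s=qt+\ell$ with $q\ge1$ and $1\le\ell\le t$, they conjectured that an extremal graph has $q+1$ classes, with density $(\ell-1)/t$ between the first two and density $1$ between all other pairs. To state the resulting value, define
\[
\Lambda(qt+a)=q+\frac{a}{2t-a}\quad(q\ge0,\ 0\le a\le t),
\qquad
\theta^*_t(s)=\frac12\left(1-\frac1{\Lambda(s-1)}\right).
\]
The conjecture predicts $\theta_t(K_s)=\theta_t^*(s)$. In particular it predicts $\theta_t(K_{t+\ell})=\frac{\ell-1}{4t}$, and this upper bound was proved in \cite{EHSSS} for $\ell\le\min\{5,t\}$.

Constructions came much later. Balogh and Lenz~\cite{BL1} proved that
\begin{equation}\label{eq:BL}
\theta_t(K_{t+\ell})\ge\frac12\left(1-\frac1\ell\right)2^{-\lceil t/2\rceil^2}\qquad(2\le\ell\le t),
\end{equation}
and in \cite{BL2} they obtained better graphs, in which the density between the two classes is a power of $1/2$. Liu, Reiher, Sharifzadeh, and Staden~\cite{LRSS} used complex spheres to prove $\theta_t(K_{qt+\ell})\ge\theta^*_t(qt+\ell)$ whenever $\ell-1\le t/2$, and showed that equality holds for $\ell=2$ and $t\in\{3,4\}$. They also disproved the conjecture for certain powers of two $t$; for example, $\theta_{16}(K_{22})>\theta^*_{16}(22)$. Using flag algebras, Balogh, Brada\v{c}, and Lidick\'y~\cite{BBL} proved $\theta_t(K_s)\le\theta_t^*(s)$ for $(t,s)=(4,11),(5,12),(6,12),(6,14)$.

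None of these constructions gives the predicted graph when the density $(\ell-1)/t$ exceeds $1/2$. In the smallest such case the known bounds were $\frac18\le\theta_3(K_6)\le\frac16$, and to our knowledge the following questions have remained open.

\begin{problem}\label{prob}
(\cite{EHSSS,BL1,BL2}) Are the bounds $\theta_3(K_6)\le\frac16$, $\theta_3(K_9)\le\frac3{10}$, and $\theta_4(K_8)\le\frac3{16}$ tight?
\end{problem}

\section{Results}

Our main result is that the lower bound predicted in \cite{EHSSS} always holds.

\begin{theorem}\label{thm:main}
For $2\le\ell\le t$,
\[
\theta_t(K_{t+\ell})\ge\frac{\ell-1}{4t}.
\]
More generally, $\theta_t(K_s)\ge\theta^*_t(s)$ for all $s>t\ge2$.
\end{theorem}

We complement it with an improvement of \eqref{eq:old}.

\begin{theorem}\label{thm:upper}
For $t\ge2$ and $s\ge t+2$,
\[
\theta_t(K_s)\le\max\left\{\theta_t^*(s),\ \frac12\left(1-\frac t{s-2}\right)\right\}.
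\]
\end{theorem}

Let $a\in\{0,\dots,t-1\}$ be the residue of $s-1$ modulo $t$. The first term attains the maximum exactly when $a(t-a)\le 2t-a$. This holds for $a\in\{0,1,2,t-1\}$, and for every $a$ if $t\le6$.

\begin{corollary}\label{cor:exact}
Let $s>t\ge2$. If $t\le6$, or if $s\equiv0,1,2,3\pmod t$, then $\theta_t(K_s)=\theta_t^*(s)$.
\end{corollary}

Thus all three bounds in Problem~\ref{prob} are tight, and for every $t\ge2$ and $q\ge1$,
\[
\theta_t(K_{2t})=\frac{t-1}{4t},\qquad
\theta_3(K_{3q+3})=\frac{2q-1}{4q+2}.
\]
For large $t$ it is better to use more than two classes, and our construction is again optimal.

\begin{theorem}\label{thm:larget}
For every $\ell\ge2$ there is a $t_0$ such that for all $t\ge t_0$,
\[
\theta_t(K_{t+\ell})=\max_{2\le k\le\ell}\ \frac{\ell+1-k}{2t}\left(1-\frac1k\right).
\]
\end{theorem}

The upper bound here is due to Liu, Reiher, Sharifzadeh, and Staden~\cite{LRSS}. They showed that it is attained when $t$ and $\ell+1-k$ are suitable powers of two and $k$ is even. By Theorem~\ref{thm:larget}, the value $\theta_t^*(t+\ell)$ is too small for every $\ell\ge6$ and all large $t$. Next, \eqref{eq:old} is asymptotically sharp in every range.

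\begin{theorem}\label{thm:asym}
As $\ell\to\infty$, uniformly in $t\ge2$,
\[
\theta_t(K_{t+\ell})=(1+o(1))\,\frac{\ell}{2(t+\ell)}.
\]
\end{theorem}

These results do not give the exact value of $\theta_t(K_s)$ for every pair $(t,s)$; see Section~\ref{sec:open}.

All the lower bounds come from one construction. Write $\ee(\phi)=\exp(2\pi\sqrt{-1}\,\phi)$. Given integers $1\le a<r$, let $\omega=\ee(1/r)$ and let
\[
S=\{\rho\,\ee(\phi):\rho>0,\ 0<\phi<a/r\}
\]
be an open sector. An ordered pair $(I,J)$ of subsets of $\Z_r$ is \textbf{compatible} if there are complex numbers $\zeta$ and $m_j$ $(j\in J)$ such that
\begin{equation}\label{eq:comp}
\omega^j\zeta+\omega^im_j\in S\qquad\text{for all }i\in I,\ j\in J.
\end{equation}
Given maps $\sigma_{gh}:[t]\to\Z_r$ for all distinct $g,h\in[k]$, a family $A_1,\dots,A_k\subseteq[t]$ is \textbf{compatible} if $(\sigma_{gh}(A_g),\sigma_{hg}(A_h))$ is compatible for all $g<h$.

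\begin{theorem}[Construction]\label{thm:constr}
Let $t,k\ge2$ and $1\le a<r$, and let maps $\sigma_{gh}:[t]\to\Z_r$ be given. Suppose that every compatible family satisfies $|A_1|+\dots+|A_k|<s$. Then for every $\epsilon>0$ and all large $n$ there is a $K_s$-free graph $G$ on $n$ vertices with $\alpha_t(G)\le\epsilon n$ and
\[
|E(G)|\ge\left(\frac a{2r}\left(1-\frac1k\right)-\epsilon\right)n^2.
\]
\end{theorem}

Section~\ref{sec:gauss} proves the main new tool, a lemma on regular polygons in Gaussian space. Section~\ref{sec:former} recalls the earlier constructions on which we build, and Section~\ref{sec:constr} proves Theorem~\ref{thm:constr}. The lower bounds are deduced in Section~\ref{sec:lower} and the upper bounds are proved in Section~\ref{sec:upper}.

\section{Properties of Gaussian space}\label{sec:gauss}

Let $\gamma$ be the standard Gaussian measure on $\C^N=\R^{2N}$, so that the $2N$ real coordinates are independent with variance one. The ball $|x|\le2\sqrt N$ has measure $1-o(1)$ as $N\to\infty$.

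The \textbf{$d$th chaos} is the space of real polynomials of degree at most $d$ that are orthogonal in $L^2(\gamma)$ to all polynomials of smaller degree. Its elements are the multiple Wiener integrals $I_d(f)$ of symmetric tensors $f\in(\R^{2N})^{\otimes d}$. We have $\|I_d(f)\|_2^2=d!\,\|f\|^2$, and for $0<e<d$,
\begin{equation}\label{eq:prod}
\E\big[I_d(f)I_e(g)I_{d-e}(h)\big]=d!\,\langle f,g\otimes h\rangle .
\end{equation}
Call a bounded sequence $(f_N)$ of symmetric $d$-tensors \textbf{flat} if for each $0<e<d$ the operator norm of $f_N$, viewed as a matrix with $e$ row indices and $d-e$ column indices, tends to zero. We use the following standard facts; see \cite{Le} for (P1) and \cite{NPbook} for the others.

\begin{itemize}
\item[(P1)] (Concentration.) For all $\beta>0$ and $r\geq 2$ there is a $C$, independent of $N$, such that $\gamma(A)\ge\beta$ implies $\gamma\{x:\dist(x,A)<C\}>1-1/r$.
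\item[(P2)] (Poincar\'e inequality.) If $F$ is $L$-Lipschitz and $F_d$ is its projection to the $d$th chaos, then $\sum_d d\|F_d\|_2^2\le L^2$.
\item[(P3)] (Hypercontractivity.) Polynomials of degree at most $d$ satisfy $\|P\|_4\le C_d\|P\|_2$, where $C_d$ depends only on $d$.
\item[(P4)] (Mehler's formula.) Let $x,w$ be independent with law $\gamma$ and let $x'=\rho\,\ee(\phi)x+\sqrt{1-\rho^2}\,w$, where $0\le\rho\le1$. If $P$ is in the $d$th chaos, then $\E[P(x')\mid x]=\rho^dP(\ee(\phi)x)$.
\item[(P5)] (Nualart and Peccati~\cite{NP}, Peccati and Tudor~\cite{PT}.) Fix $d_1,\dots,d_m\ge1$. If each sequence $(f_{p,N})_N$ is flat and the covariance matrices of the vectors $(I_{d_p}(f_{p,N}))_{p\le m}$ converge, then these vectors converge in distribution to a centered Gaussian vector.
\end{itemize}
The usual hypothesis in (P5) is that the contractions $f\otimes_e f$ tend to zero. This follows from flatness, because $\|f\otimes_ef\|$ is at most $\|f\|$ times the corresponding operator norm.

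\begin{lemma}\label{lem:polygon}
Let $r\ge2$, $\omega=\ee(1/r)$, and $\beta,\delta,\epsilon\in(0,1)$. If $N$ is large enough, then for every measurable $A\subseteq\C^N$ with $\gamma(A)\ge\beta$ there are $z,u\in\C^N$ such that
\[
|z|\le\delta\sqrt N\qquad\text{and}\qquad\dist(z+\omega^iu,A)<\epsilon\quad\text{for all }i\in\Z_r.
\]
\end{lemma}

The point is that the error $\epsilon$ is an arbitrarily small constant, although typical points have norm of order $\sqrt N$. Concentration alone only gives a large constant.

The lemma is a Gaussian relative of the same-set hitting theorems of H\k{a}z{\l}a, Holenstein, and Mossel~\cite{HHM}. Their result for three or more variables needs a correlation smaller than one, whereas two vertices of our polygon determine the rest. P\'alv\"olgyi~\cite{Pa} proved a related statement for colorings of spheres. The first two steps below are a qualitative form of the decomposition of Gaussian polynomials used by De and Servedio~\cite{DS}.

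\begin{proof}
Suppose there are counterexamples $A_N$ for infinitely many $N$. Fix a nonprincipal ultrafilter on these $N$; all limits in $N$ are taken along it. Let
\[
F_N(x)=\max\{0,\,1-\dist(x,A_N)/\epsilon\}.
\]
This function is $(1/\epsilon)$-Lipschitz, takes values in $[0,1]$, and has mean at least $\beta$. Put $\rho=\delta/2$, let $z,u$ be independent with law $\gamma$, and set
\[
x_i=\rho z+\sqrt{1-\rho^2}\,\omega^iu\qquad(i\in\Z_r).
\]
Each $x_i$ has law $\gamma$. Since $\Pr(|\rho z|>\delta\sqrt N)\to0$, we reach a contradiction once we prove
\begin{equation}\label{eq:goal}
\lim_N\E\prod_{i}F_N(x_i)>0.
\end{equation}

\emph{Step 1: generators.} Let $\mathcal H$ be the ultraproduct of the real Hilbert spaces $L^2(\gamma)$. It consists of the bounded sequences modulo null sequences, with inner product $\lim_N\E[G_NG_N']$. Let $\mathcal C_d$ be the closed subspace represented by sequences from the $d$th chaos, and let $\mathcal A_d=\mathcal C_0\oplus\dots\oplus\mathcal C_d$. By (P3), pointwise multiplication is a continuous bilinear map $\mathcal A_d\times\mathcal A_e\to\mathcal A_{d+e}$. By (P2), the element $F=(F_N)$ lies in the closure of $\bigcup_d\mathcal A_d$.

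For $d\ge1$, let $\mathcal P_d$ consist of the elements of $\mathcal C_d$ orthogonal to all products $GG'$ with $G\in\mathcal C_e$, $G'\in\mathcal C_{d-e}$, and $0<e<d$. Then $\mathcal A_d$ is the closed span of $\mathcal A_{d-1}$, these products, and $\mathcal P_d$. By induction and continuity of multiplication, $\mathcal A_d$ is the closed span of the monomials of total degree at most $d$ in elements of $\mathcal P_1,\dots,\mathcal P_d$. Hence $F$ is a limit of polynomials in countably many elements of $\bigcup_d\mathcal P_d$.

The rotations $(R_\phi G)(x)=G(\ee(\phi)x)$ act isometrically on $\mathcal H$. They preserve each $\mathcal C_d$ and respect products, so they preserve each $\mathcal P_d$. For $P\in\mathcal P_d$, the map $\phi\mapsto R_\phi P$ is a trigonometric polynomial of degree at most $d$, so the rotations of $P$ span a finite-dimensional invariant space. Add these spaces one at a time for our countably many elements, taking orthogonal complements. We obtain a finite or infinite orthonormal sequence $P_1,P_2,\dots$, with $P_p\in\mathcal P_{d_p}$, such that
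\begin{itemize}
\item the sequence splits into consecutive finite \textbf{blocks}, each spanning a rotation-invariant subspace of one $\mathcal P_d$;
\item there are polynomials $h_1,h_2,\dots$, each in finitely many variables, with $h_m(P_1,P_2,\dots)\to F$ in $\mathcal H$.
\end{itemize}

\emph{Step 2: a Gaussian limit.} Represent $P_p$ by $P_{p,N}=I_{d_p}(f_{p,N})$. The sequence $(f_{p,N})$ is flat. Otherwise the top singular vectors of one of its matrices would, by \eqref{eq:prod}, give a product that is not orthogonal to $P_p$.

Each of $z,x_0,\dots,x_{r-1}$ is the image of $(z,u)$ under a real linear map $L$ for which $L^{\mathsf T}$ is an isometry. The function $P_{p,N}\circ L$ is the integral of $(L^{\mathsf T})^{\otimes d_p}f_{p,N}$, which is again flat. So by (P5) the variables $P_{p,N}(x_i)$ and $P_{p,N}(z)$ converge, in finite-dimensional distributions, to a centered Gaussian family $\xi^i_p$, $\chi_p$. (To apply (P5), pass to a subsequence on which the finitely many quantities in question approach their limits along the ultrafilter.)

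Any two of $z,x_0,\dots,x_{r-1}$ are related as in (P4). Thus each limiting covariance has the form $c\,\langle P_p,R_\phi P_{p'}\rangle$ for a real number $c$, and it vanishes if $p,p'$ lie in different blocks. Also $\E[\xi^i_p\chi_{p'}]=\rho^{d_p}\langle P_p,P_{p'}\rangle$. Therefore:
\begin{itemize}
\item[(a)] each of $\xi^i=(\xi^i_p)_p$ and $(\chi_p)_p$ is a sequence of independent standard Gaussians;
\item[(b)] the variables belonging to different blocks form independent families;
\item[(c)] $\xi^i_p=\rho^{d_p}\chi_p+\nu^i_p$, where $(\nu^i_p)_{i,p}$ is a centered Gaussian family independent of $(\chi_p)_p$.
\end{itemize}

Let $\tilde h_m=\min\{1,\max\{0,h_m\}\}$. Since $0\le F_N\le1$, we still have
\[
\lim_{m\to\infty}\lim_N\|F_N-\tilde h_m(P_{1,N},P_{2,N},\dots)\|_2=0.
\]
The functions $\tilde h_m$ are bounded and continuous. By convergence in distribution, $\tilde h_m(\xi^0)$ is therefore a Cauchy sequence in $L^2$. Its limit is $f(\xi^0)$ for a measurable $f$ with values in $[0,1]$ and mean at least $\beta$. Approximating one factor at a time, we get
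\[
\lim_N\E\prod_iF_N(x_i)=\E\prod_if(\xi^i).
\]

\emph{Step 3: positivity.} The event $f(\xi^0)>0$ has positive probability. By the martingale convergence theorem there are an index $K$ ending a block and a bounded set $D\subseteq\R^K$ of positive measure such that
\[
\Pr\big(f(\xi^0)>0\mid\xi^0_{\le K}=v\big)>1-\tfrac1{2r}\qquad\text{for all }v\in D.
\]
Condition on all the variables $\xi^i_p$ with $p\le K$. If $\xi^i_{\le K}\in D$ for every $i$, then (a), (b), and the union bound show that $\prod_if(\xi^i)>0$ with conditional probability at least $1/2$.

It remains to show that with positive probability $\xi^i_{\le K}\in D$ for every $i$. Translation is continuous in $L^1(\R^K)$, so $\bigcap_i(D-\nu^i_{\le K})$ has positive measure whenever all the vectors $\nu^i_{\le K}$ are short enough. This happens with positive probability, since they form a centered Gaussian vector. The vector $(\rho^{d_p}\chi_p)_{p\le K}$ is independent of them and has an everywhere positive density, so it lands in this intersection with positive probability. By (c), this proves \eqref{eq:goal}.
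\end{proof}

\section{Former constructions}\label{sec:former}

\textbf{The complex Bollob\'as-Erd\H{o}s graph}, \cite{LRSS}. The two classes are copies of a high-dimensional complex sphere. Within a class, $x$ is joined to the points near $\omega x,\dots,\omega^{t-1}x$, where $\omega=\ee(1/t)$. Concentration of measure then puts a $K_t$ in every large set. Points $x,y$ in different classes are joined when $\langle x,y\rangle$ lies well inside a sector of angle $2\pi a/t$. This graph is $K_{t+a+1}$-free if $a\le t/2$, which is exactly the range in which the sector is convex. The case $t=2$ is essentially the graph of \cite{BE}.

We keep this rule for the cross edges, but we treat the two classes differently. In the first class we use only the cliques supplied by Lemma~\ref{lem:polygon}, whose vertices are displaced from $u,\omega u,\omega^2u,\dots$ by the \emph{same} vector $z$. This lets us use convexity of the complement of the sector when $a>t/2$.

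\textbf{Products and random blow-ups.} Products of spheres were used by Balogh and Lenz~\cite{BL1,BL2}, and multipartite product constructions appear in \cite{LRSS}. Following R\"odl~\cite{Ro}, Balogh and Lenz also blew up a hypergraph and thinned it at random, so that every clique in its shadow lies in one hyperedge. We use both ideas.

\section{Construction}\label{sec:constr}

Fix $1\le a<r$. We first build a weighted model for one pair of classes.

\begin{lemma}\label{lem:pair}
For all $\alpha,\beta\in(0,1)$ there are finite probability spaces $X$ and $Y$, a bipartite graph between them, and families of $\Z_r$-indexed tuples in $X$ and in $Y$, called \textbf{polygons}, with the following properties.
\begin{itemize}
\item[(i)] Independent random points of $X$ and $Y$ are adjacent with probability at least $a/r-\alpha$.
\item[(ii)] Every subset of $X$ or of $Y$ of measure at least $\beta$ contains all entries of some polygon.
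\item[(iii)] If $(x_i)$ and $(y_j)$ are polygons in $X$ and $Y$, and $x_i$ is adjacent to $y_j$ for all $i\in I$ and $j\in J$, then $(I,J)$ is compatible.
\end{itemize}
\end{lemma}

\begin{proof}
Put $M(x,y)=N^{-1/2}\sum_{h=1}^Nx_h\overline{y_h}$. For independent $x,y$ with law $\gamma$, this converges in distribution to a rotation-invariant complex Gaussian $Z$ as $N\to\infty$. We have $\Pr(Z\in S)=a/r$. Choose $\eta\in(0,1)$ so that the closed disc of radius $2\eta$ about $Z$ lies in $S$ with probability greater than $a/r-\alpha$. Take $C$ from (P1) for $\beta/2$ and $r$. Set $\epsilon=\eta/8$ and $\delta=\eta/(2C+2)$, and finally take $N$ large.

Partition the ball $|x|\le2\sqrt N$ into finitely many cells of positive measure and diameter at most $\epsilon$. Pick a point in each cell and give it mass proportional to the Gaussian measure of the cell. Let $X$ and $Y$ be two copies of this space.
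\begin{itemize}
\item Join $x\in X$ to $y\in Y$ if the closed disc of radius $\eta$ about $M(x,y)$ lies in $S$.
\item A tuple $(x_i)$ in $X$ is a polygon if there are $z,u\in\C^N$ with $|z|\le\delta\sqrt N$ and $|x_i-z-\omega^iu|\le2\epsilon$ for all $i$.
\item A tuple $(y_j)$ in $Y$ is a polygon if there is a $y\in\C^N$ with $|y_j-\omega^{-j}y|\le C+1$ for all $j$.
\end{itemize}

Moving $x$ and $y$ within their cells changes $M(x,y)$ by at most $4\epsilon<\eta$. This gives (i) for large $N$.

For (ii), the cells of a set of measure at least $\beta$ have a union $A$ with $\gamma(A)\ge\beta/2$. In $X$, apply Lemma~\ref{lem:polygon} to $A$. In $Y$, (P1) and the union bound give a $y$ with $\dist(\omega^{-j}y,A)<C$ for all $j$. In both cases, replace the nearby points of $A$ by the chosen points of their cells.

For (iii), let $\zeta=M(z,y)$ and $m_j=M(u,y_j)$. By the Cauchy-Schwarz inequality,
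\begin{align*}
|M(x_i,y_j)-\omega^j\zeta-\omega^im_j|
&\le|M(x_i-z-\omega^iu,\,y_j)|+|M(z,\,y_j-\omega^{-j}y)|\\
&\le4\epsilon+\delta(C+1)=\eta .
\end{align*}
So $\omega^j\zeta+\omega^im_j\in S$ whenever $x_i$ and $y_j$ are adjacent.
\end{proof}

For every pair $g<h$ in $[k]$ we take spaces $(X_{gh},X_{hg})=(X,Y)$ from Lemma~\ref{lem:pair}. Let $V_g=\prod_{h\ne g}X_{gh}$, with product measure $\mu_g$. A \textbf{box} is a Cartesian product of polygons, one from each factor.

\begin{lemma}\label{lem:box}
Given $\alpha,\beta\in(0,1)$, the spaces can be chosen so that each pair satisfies (i) and (iii) of Lemma~\ref{lem:pair} and every subset of $V_g$ of measure at least $\beta$ contains a box.
\end{lemma}

\begin{proof}
Let $\beta_0=2^{-k}\beta$ and treat the pairs one at a time. We maintain that if $m$ factors of $V_g$ have been chosen, then every subset of their product of measure at least $2^m\beta_0$ contains a box. For $m=0$ the product is a single point, which counts as a box.

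Let $b$ bound the number of boxes in each current product, and apply Lemma~\ref{lem:pair} to the next pair with $\beta_0/b$ in place of $\beta$. Suppose a product $V'$ of $m$ factors receives a new factor $X'$, and let $U\subseteq V'\times X'$ have measure at least $2^{m+1}\beta_0$. The points of $X'$ whose fibers in $U$ have measure at least $2^m\beta_0$ form a set of measure at least $\beta_0$. Each such fiber contains a box, so one box is contained in the fibers over a set of measure at least $\beta_0/b$. That set contains a polygon, and so $U$ contains a box.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:constr}]
Take the spaces of Lemma~\ref{lem:box} with $\alpha,\beta$ small in terms of $\epsilon$. Join $v\in V_g$ to $v'\in V_h$ if the $X_{gh}$-coordinate of $v$ is adjacent to the $X_{hg}$-coordinate of $v'$. Each box in $V_g$ defines an \textbf{admissible} tuple $(v_1,\dots,v_t)$: the $X_{gh}$-coordinate of $v_p$ is the entry with index $\sigma_{gh}(p)$ of the polygon in that factor. Entries of an admissible tuple may repeat.

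Let $m=\lfloor n/k\rfloor$. Form $W_g$ by replacing each $v\in V_g$ with a class of $\lfloor\mu_g(v)m\rfloor$ vertices, and blow up the cross edges. Consider the ordered $t$-tuples of distinct vertices of $W_g$ that lie over admissible tuples. Select each independently with probability $m^{5/4-t}$.

Let $U\subseteq W_g$ with $|U|\ge3\beta m$. The classes in which $U$ has at least a $\beta$ fraction of the vertices have total measure at least $\beta$, so they contain a box. Hence $U$ contains at least $cm^t$ candidate tuples, where $c>0$ is independent of $m$ and $U$. The probability that none is selected is at most $\exp(-cm^{5/4})$. There are at most $2^m$ sets $U$, so with high probability each of them contains a selected tuple.

Call two distinct selected tuples \textbf{bad} if together they cover at most $2t-2$ vertices, and three distinct selected tuples bad if they cover at most $3t-3$. The expected number of bad configurations is $O(m^{1/2}+m^{3/4})$. Fix an outcome in which there are $o(m)$ of them and every set $U$ as above contains a selected tuple. Delete the vertices of the bad configurations, along with all tuples through them. Then delete the vertices of $W_g$ that lie in no remaining tuple; there are fewer than $3\beta m$ of these. Turn each remaining tuple into a clique, and add isolated vertices to reach order $n$. The resulting graph $G$ satisfies $\alpha_t(G)\le(6\beta+o(1))n$ and
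\[
|E(G)|\ge\left(\frac12\Big(1-\frac1k\Big)\Big(\frac ar-\alpha\Big)-3\beta-o(1)\right)n^2 .
\]

Every nonempty clique in $W_g$ lies in one selected tuple. Indeed, suppose that it has an edge $xy$ in a tuple $T$ and a vertex $w\notin T$. Then $T$ and the tuples containing $xw$ and $yw$ form a bad pair or a bad triple. Now let $K$ be a clique in $W_1\cup\dots\cup W_k$, and let $A_g\subseteq[t]$ be the set of positions that $K\cap W_g$ occupies in its tuple. By Lemma~\ref{lem:pair}(iii), the family $A_1,\dots,A_k$ is compatible. Hence $|K|=\sum_g|A_g|<s$.
\end{proof}

\section{Proofs of the lower bounds in Theorems~\ref{thm:main}, \ref{thm:larget}, and \ref{thm:asym}}\label{sec:lower}

What remains is plane geometry. The \textbf{distance} between $i,i'\in\Z_r$ is the distance from $(i-i')/r$ to the nearest integer. A set $I\subseteq\Z_r$ is \textbf{short} if it is contained in $a$ cyclically consecutive residues. It is \textbf{one-sided} if $0$ is not in the convex hull of $\{\omega^i:i\in I\}$. In that case these points lie in an open half circle, so $|I|\le\lceil r/2\rceil$. For every $m\in\C$, the set $\{i:\omega^im\in S\}$ is short.

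\begin{lemma}\label{lem:plane}
Let $(I,J)$ be compatible.
\begin{itemize}
\item[(i)] If $a\ge r/2$, then $I$ or $J$ is short.
\item[(ii)] If $a\le r/2$ and one of $I,J$ is not one-sided, then the other is short.
\item[(iii)] In all cases, $|I|+|J|\le r+a$.
\item[(iv)] Let $\eta^3\ge a/r$. If $J$ has two elements at distance at least $\eta$, then $I$ does not have three elements at pairwise distance at least $\eta$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The complement of $S$ is a closed convex cone, so it is closed under addition. If $J$ is not short, then $\omega^j\zeta\notin S$ for some $j\in J$. By \eqref{eq:comp}, $\omega^im_j\in S$ for all $i\in I$. Thus $I$ is short.

(ii) Now $S$ is convex. If $I$ is not one-sided, average \eqref{eq:comp} over $i\in I$ with weights that make the average of $\omega^i$ zero. We get $\omega^j\zeta\in S$ for all $j\in J$, so $J$ is short. If $J$ is not one-sided, average over $j\in J$ in the same way. We get $\omega^im\in S$ for all $i\in I$, where $m$ is the average of the $m_j$. So $I$ is short.

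(iii) Either one of the sets is short, or both are one-sided and $|I|+|J|\le r+1$.

(iv) Suppose $I$ has three such elements. Then $\eta\le1/3$, so the angle of $S$ is at most $2\pi\eta^3<\pi\eta/2$. For one of the two given elements $j$, the point $c=\omega^j\zeta$ is zero or makes an angle of at least $\pi\eta$ with the positive real axis. Hence every $P\in S$ satisfies $|P-c|\ge|P|\sin(\pi\eta/2)\ge\eta|P|$.

The three points $P_i=c+\omega^im_j$ lie in $S$ and on a circle of radius $R=|m_j|$ about $c$. So $0<|P_i|\le R/\eta$, and therefore $0<\operatorname{Im}P_i\le2\pi\eta^2R$. The triangle they form has circumradius $R$ and sides at least $2R\sin(\pi\eta)\ge4\eta R$. Each of its altitudes is thus at least $(4\eta R)^2/(2R)=8\eta^2R$. Such a triangle does not fit in a strip of width $2\pi\eta^2R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:constr} with $k=2$, $r=t$, $a=\ell-1$, and bijections $\sigma_{12},\sigma_{21}$. By Lemma~\ref{lem:plane}(iii) we may take $s=t+\ell$, which proves the first statement.

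Now let $s-1=qt+a$ with $q\ge1$ and $0\le a<t$, and write $\Lambda=\Lambda(s-1)=q-1+\frac{2t}{2t-a}$. By the Erd\H{o}s-Rogers theorem~\cite{ER}, there are $K_{t+1}$-free graphs whose $K_t$-independence number is sublinear. Take $q-1$ of them, each on $n/\Lambda$ vertices. On the remaining $\frac{2t}{2t-a}\cdot\frac n\Lambda$ vertices put the $K_{t+a+1}$-free graph just constructed, or another Erd\H{o}s-Rogers graph if $a=0$. Join these $q$ graphs completely. The result is $K_s$-free, has small $K_t$-independence number, and misses at most $(1/\Lambda+o(1))n^2/2$ edges.
\end{proof}

For more than two classes, we need labelings such that a set which is short in one of them is spread out in all the others.

\begin{lemma}\label{lem:units}
Fix $k\ge2$, and let $u_1,\dots,u_k$ be independent uniformly random units of $\Z_r$. As $r\to\infty$, the vector $(u_gu_h^{-1}/r)_{g\ne h}$ becomes equidistributed in $(\R/\Z)^{k(k-1)}$.
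\end{lemma}

\begin{proof}
We use Weyl's criterion. Let $(n_{gh})$ be a nonzero integer vector, say with $n_{12}\ne0$. For fixed $u_2,\dots,u_k$, the sum of $\ee(\sum n_{gh}u_gu_h^{-1}/r)$ over $u_1$ is, up to a factor of modulus one, a Kloosterman sum $\sum_{u}\ee((bu+b'u^{-1})/r)$ with $b=\sum_{h\ne1}n_{1h}u_h^{-1}$. By the Weil bound \cite[Corollary 11.12]{IK}, its modulus is at most $\tau(r)\gcd(b,r)^{1/2}r^{1/2}$, where $\tau$ is the divisor function.

Fix $u_3,\dots,u_k$. A divisor $d$ of $r$ divides $b$ for at most $|n_{12}|r/d$ values of $u_2$, so $\sum_{u_2}\gcd(b,r)^{1/2}\le|n_{12}|\tau(r)r$. The expectation of the character therefore has modulus at most $|n_{12}|\tau(r)^2r^{3/2}/\varphi(r)^2=o(1)$.
\end{proof}

\begin{lemma}\label{lem:labels}
Let $k\ge3$ and $a\ge2(k-1)$. For all large $r$ there are bijections $\sigma_{gh}:\Z_r\to\Z_r$ such that every compatible family $A_1,\dots,A_k\subseteq\Z_r$ satisfies $\sum_g|A_g|\le r+a+k-2$.
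\end{lemma}

\begin{proof}
Put $\eta=1/(20ak)$ and take $r$ large, so that in particular $\eta^3\ge a/r$. By Lemma~\ref{lem:units} there are units $u_1,\dots,u_k$ such that each $u_gu_h^{-1}/r$ with $g\ne h$ is within $1/(10a^2)$ of $1/a$ modulo one. Let $\sigma_{gh}(p)=u_hp$.

Suppose $u_fA$ is short and $h\ne f$. Modulo one, the set $u_hA/r$ lies in a translate of $\{p\psi:0\le p<a\}$, where $|\psi-1/a|\le1/(10a^2)$. Consequently,
\begin{itemize}
\item[(a)] the elements of $u_hA$ are at pairwise distance at least $\eta$;
\item[(b)] if $u_hA$ is one-sided, then $|A|\le a/2+1$.
\end{itemize}
For (b), note that the corresponding points $p/a$ lie in an open arc of length $1/2+1/(10a)$.

Let $A_1,\dots,A_k$ be compatible. We may assume that $\sum|A_g|>r$. Every subset of $\Z_r$ of size at least $r/(4k)$ has three elements at pairwise distance at least $\eta$, as one sees by choosing them greedily. By Lemma~\ref{lem:plane}(iv), at most one of the $A_g$ is this large. So some $A_f$ has more than $3r/4$ elements, and none of its images is one-sided. By Lemma~\ref{lem:plane}(ii), $u_fA_g$ is short for every $g\ne f$. In particular $|A_g|\le a$.

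If at most one $g\ne f$ has $|A_g|\ge2$, we are done. Otherwise let $h$ be the largest such index and let $g<h$ be any other one. The pair $(u_hA_g,u_gA_h)$ is compatible, and both of its sets satisfy (a). Lemma~\ref{lem:plane}(iv) gives $|A_g|=2$. Moreover, $u_hA_g$ is not short, because $\eta>a/r$. So $u_gA_h$ is one-sided by Lemma~\ref{lem:plane}(ii), and $|A_h|\le a/2+1$ by (b). Altogether,
\[
\sum_g|A_g|\le r+2(k-2)+a/2+1\le r+a+k-2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:larget}]
Let $k$ be the smallest integer attaining the maximum, and put $a=\ell+1-k$. If $k=2$, use Theorem~\ref{thm:main}. If $k\ge3$, then comparing $k$ with $k-1$ gives $\ell+1>k(k-1)$, so $a\ge(k-1)^2\ge2(k-1)$. Apply Theorem~\ref{thm:constr} with $r=t$ and the maps of Lemma~\ref{lem:labels}, noting that $t+a+k-2<t+\ell$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:asym}]
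The upper bound is \eqref{eq:old}. For the lower bound, it suffices to consider sequences of pairs $(t,\ell)$ with $\ell\to\infty$ and $\ell/t\to c\in[0,\infty]$. If $c=\infty$, Theorem~\ref{thm:main} gives $\theta_t(K_{t+\ell})\to1/2$, as required.

Suppose $c=0$. Fix $k\ge3$ and $a=k^2$, and let $m=\lfloor\ell/(a+k)\rfloor$ and $r=\lceil t/m\rceil$. Then $r\sim(a+k)t/\ell\to\infty$. Compose a map $[t]\to\Z_r$ whose fibers have size at most $m$ with the maps of Lemma~\ref{lem:labels}. Compatible families now have total size at most $m(r+a+k-2)<t+\ell$. Theorem~\ref{thm:constr} gives
\[
\theta_t(K_{t+\ell})\ge(1-o(1))\,\frac{k-1}{k+1}\cdot\frac\ell{2t},
\]
and $k$ is arbitrary.

Suppose $0<c<\infty$, so that $t\to\infty$. Fix $k\ge2$ and a positive rational $d=a/r<c/(1+c)$. For each $g$, let the maps $\sigma_{gh}$, $h\ne g$, be the coordinates of a map $[t]\to\Z_r^{k-1}$ whose fibers have size at most $\lceil t/r^{k-1}\rceil$. For a compatible family put $\nu_{gh}=|\sigma_{gh}(A_g)|/r\in[0,1]$. By Lemma~\ref{lem:plane}(iii) we have $\nu_{gh}+\nu_{hg}\le1+d$, and clearly
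\[
\sum_g|A_g|\le(t+r^{k-1})\sum_g\prod_{h\ne g}\nu_{gh}.
\]
The last sum is nondecreasing and affine in each pair $(\nu_{gh},\nu_{hg})$. Its maximum is therefore attained with every pair equal to $(1,d)$ or $(d,1)$. It then equals $\sum_gd^{s_g}$, where the $s_g$ are the out-degrees of a tournament. If two out-degrees are equal, reversing the arc between those two vertices increases the sum. So the maximum is $1+d+\dots+d^{k-1}<1/(1-d)<1+c$. Thus $\sum|A_g|<t+\ell$ for large $t$, and Theorem~\ref{thm:constr} gives $\theta_t(K_{t+\ell})\ge\frac d2(1-\frac1k)$. Now let $k\to\infty$ and $d\to c/(1+c)$.
\end{proof}

\section{Upper bounds}\label{sec:upper}

We first reduce to a weighted problem, along the lines of \cite{EHSSS,LRSS}. A \textbf{pattern} is a symmetric matrix $B=(b_{ij})$ with $b_{ii}=1$ and $0\le b_{ij}<1$ for $i\ne j$. Its entries stand for densities of non-edges. Put
\[
Q(y)=2\sum_iy_i-y^{\mathsf T}By,\qquad\lambda(B)=\max_{y\ge0}Q(y).
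\]
By scaling, $1/\lambda(B)$ is the minimum of $x^{\mathsf T}Bx$ over probability vectors $x$.

For $0\le b<1$ and a positive integer $c$, let $\phi_b(c)=c-\lfloor bc\rfloor\ge1$. A \textbf{plan} consists of an ordering of the indices and, for each $i$, a number $w_i$ obtained from $t$ by applying the maps $\phi_{b_{ij}}$ with $j$ earlier than $i$, once each and in any order. Let $\kappa(B)$ be the largest value of $\sum_iw_i$ over all plans. Write $B-v$ for the pattern with index $v$ deleted. Placing $v$ last shows that
\begin{equation}\label{eq:last}
\kappa(B)\ge\kappa(B-v)+w\quad\text{for an integer $w\in[t]$ with }w\ge t\Big(1-\sum_{j\ne v}b_{vj}\Big).
\end{equation}

\begin{lemma}\label{lem:reduce}
For $s>t$ we have $2\theta_t(K_s)\le\sup\{1-1/\lambda(B):\kappa(B)<s\}$.
\end{lemma}

\begin{proof}
Fix $\eta>0$ and choose $\epsilon$ small in terms of $\eta,s,t$. Let $G$ be a large $K_s$-free graph on $n$ vertices, with $\alpha_t(G)/n$ small in terms of $\epsilon$. By the Regularity Lemma, $G$ has an $\epsilon$-regular partition into at least $1/\epsilon$ and at most boundedly many clusters $V_i$. We may assume that $\alpha_t(G)<\epsilon|V_i|$.

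Set $D_{ij}=\max\{0,d(V_i,V_j)-\eta\}$ for regular pairs, and $D_{ij}=0$ otherwise, including when $i=j$. Then $2|E(G)|/n^2\le\max x^{\mathsf T}Dx+2\eta$, where $x$ ranges over probability vectors. Take a maximizer with minimal support. Distinct $i,j$ in its support have $D_{ij}>0$, since otherwise the form is affine under moving weight between $i$ and $j$ and the support could be reduced. So $b_{ij}=1-D_{ij}$ defines a pattern $B$ on the support, and $\max x^{\mathsf T}Dx=1-1/\lambda(B)$.

It remains to show that $\kappa(B)<s$. Otherwise some plan has an initial segment $1,\dots,k$ with $k\le s$ and $w_1+\dots+w_k\ge s$. For $i=k,k-1,\dots,1$ we choose a clique of size $w_i$ in $V_i$. We maintain sets $U_j\subseteq V_j$ for $j\le i$, initially $U_j=V_j$, that are completely joined to all vertices chosen so far. Each $U_j$ will keep at least a fraction $\eta2^{-t-1}$ of its vertices at each step, so always $|U_j|>(s+1)\epsilon|V_j|$.

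At step $i$, all but $s\epsilon|V_i|$ vertices of $U_i$ have at least $(d(V_i,V_j)-\epsilon)|U_j|$ neighbors in $U_j$ for every $j<i$. Among them there is a clique $T$ of size $t$. Go through the indices $j<i$ in the order that defines $w_i$. If currently $|T|=c$, then on average a vertex of $U_j$ has at most $c(b_{ij}-\eta/2)$ non-neighbors in $T$. By Markov's inequality, at least a fraction $\eta/2$ of $U_j$ has at most $\lfloor cb_{ij}\rfloor$ of them. Hence a fraction at least $\eta2^{-t-1}$ of $U_j$ is completely joined to one subset of $T$ of size $\phi_{b_{ij}}(c)$. Replace $T$ and $U_j$ by these subsets. At the end of the step $|T|=w_i$. The chosen cliques together contain $K_s$, a contradiction.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:larget}]
We include the short argument for this bound of \cite{LRSS}, which holds for every $t$. Let $B$ have $k\ge2$ indices and $\kappa(B)<t+\ell$, and let $d=\max_{i\ne j}(1-b_{ij})$. A plan that starts with a pair attaining $d$ shows that $\kappa(B)\ge t+td+k-2$. Hence $0<d\le(\ell+1-k)/t$. Since $1-1/\lambda(B)\le d(1-1/k)$, and patterns with one index have $\lambda=1$, Lemma~\ref{lem:reduce} finishes the proof.
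\end{proof}

Theorem~\ref{thm:upper} follows at once from Lemma~\ref{lem:reduce} and the next lemma.

\begin{lemma}\label{lem:weighted}
Every pattern $B$ satisfies $\lambda(B)\le\Psi(\kappa(B))$, where $\Psi(c)=\max\{\Lambda(c),(c-1)/t\}$.
\end{lemma}

\begin{proof}
The function $\Lambda$ is increasing, is convex on $[0,t]$, and satisfies $\Lambda(0)=0$ and $\Lambda(c+t)=\Lambda(c)+1$. Convexity gives $\Lambda(c)\le c/t$ and $\Lambda(c)+\Lambda(c')\le\Lambda(c+c')$. Therefore
\begin{equation}\label{eq:super}
\Psi(c)+\Lambda(w)\le\Psi(c+w).
\end{equation}

We use induction on the number $k$ of indices. For $k=1$ we have $\lambda=1$ and $\kappa=t$, so let $k\ge2$. Replacing entries smaller than $1/t$ by zero does not change $\kappa$ and does not decrease $\lambda$. So assume that every nonzero entry is at least $1/t$. Call $i\ne j$ \textbf{neighbors} if $b_{ij}>0$.

Let $y$ maximize $Q$. If some $y_i=0$, delete $i$ and apply induction and \eqref{eq:last}. So we may assume $y>0$. Then $By$ is the all-ones vector and $\lambda(B)=\sum y_i$. Choose $v$ with $m=y_v$ minimal, and put $\sigma=\sum_{j\ne v}b_{vj}$. We have
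\begin{equation}\label{eq:m}
1-m=\sum_{j\ne v}b_{vj}y_j\ge m\sigma,\qquad\text{so}\qquad m\le\frac1{1+\sigma}.
\end{equation}
The number $w$ in \eqref{eq:last} satisfies $\Lambda(w)=\frac w{2t-w}\ge\max\{0,\frac{1-\sigma}{1+\sigma}\}$.

\emph{Case 1: $v$ has at most one neighbor.} Choose $j\ne v$ with $b_{vj}=\sigma$. Form $y'$ from $y$ by setting $y'_v=0$ and $y'_j=y_j+m\sigma$. The gradient of $Q$ vanishes at $y$, so
\[
\lambda(B-v)\ge Q(y')=\lambda(B)-m^2(1-\sigma^2)\ge\lambda(B)-\frac{1-\sigma}{1+\sigma}\ge\lambda(B)-\Lambda(w).
\]
Now use induction, \eqref{eq:last}, and \eqref{eq:super}.

\emph{Case 2: every pair of neighbors contains $v$.} Here $y_j=1-b_{vj}m$ for $j\ne v$, and $\kappa(B-v)=(k-1)t$. By \eqref{eq:m},
\[
\lambda(B)=k-1+m(1-\sigma)\le k-1+\Lambda(w)\le\Lambda(\kappa(B)).
\]

\emph{Case 3: $v$ has at least two neighbors, and some pair of neighbors avoids $v$.} We show that $\kappa(B)\ge t\lambda(B)+1$. Build a plan greedily. Every index starts with capacity $t$. At each step choose an unchosen index $j$ of largest capacity, taking $v$ only if it is the unique such index. Let $w_j$ be its capacity, and apply $\phi_{b_{ij}}$ to the capacity of every unchosen $i$. Number the indices in the order chosen. For $j<i$, let $c_{ij}$ be the capacity of $i$ just before $j$ is chosen. Then
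\[
c_{ij}\le w_j,\qquad c_{iv}\le w_v-1\ \ (i>v),\qquad t-w_i=\sum_{j<i}\lfloor b_{ij}c_{ij}\rfloor .
\]
Define
\[
x_i=\sum_jb_{ij}w_j-t=\sum_{j>i}b_{ij}w_j+\sum_{j<i}\big(b_{ij}w_j-\lfloor b_{ij}c_{ij}\rfloor\big).
\]
Every term on the right is nonnegative, and for $i\ne v$ the term with $j=v$ is at least $b_{iv}$. Since $By$ is the all-ones vector, \eqref{eq:m} gives
\begin{equation}\label{eq:excess}
\sum_jw_j-t\lambda(B)=\sum_iy_ix_i\ge1-m+mE,\qquad\text{where }E=\sum_ix_i-\sigma\ge0.
\end{equation}
So we are done if $E\ge1$. Write $E=\sum_{j<i}e_{ij}$, where
\[
e_{ij}=b_{ij}(w_i+w_j)-\lfloor b_{ij}c_{ij}\rfloor-b_{ij}\mathbf 1_{v\in\{i,j\}}.
\]
For $i\ne v$ we have $e_{ij}\ge b_{ij}w_i$, while
\begin{equation}\label{eq:ev}
e_{vj}=b_{vj}(w_v-1)+b_{vj}w_j-\lfloor b_{vj}c_{vj}\rfloor\ge0.
\end{equation}

Call $i\ne v$ \textbf{late} if it has an earlier neighbor, or equivalently if $w_i<t$. A late index satisfies
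\begin{equation}\label{eq:late}
\sum_{j<i}e_{ij}\ge w_i\sum_{j<i}b_{ij}\ge\frac{w_i(t-w_i)}t\ge1-\frac1t.
\end{equation}
By the case assumption there is a late index. If there are two, then $E\ge2-2/t\ge1$. We may thus assume that there is exactly one late index $i$, and that $e_{vj}<1/t$ for all $j<v$.

A neighbor of $v$ that comes after $v$ is late, so $v$ has an earlier neighbor. Then \eqref{eq:ev} forces $w_v=1$, and by the rule for ties $v$ is last. By \eqref{eq:ev} again, every neighbor $j$ of $v$ has $w_j=c_{vj}\ge2$. All of these neighbors except the first have $c_{vj}<t$, and so are late. Thus $v$ has exactly two neighbors $j<i$, with $w_j=t$ and $w_i=\phi_{b_{vj}}(t)\ge2$.

If $w_i\le t-2$, then \eqref{eq:late} gives $E\ge1$. Otherwise $w_i=t-1$ and $t\ge3$. In this case $\lfloor tb_{vj}\rfloor=1$ and $\lfloor(t-1)b_{vi}\rfloor=t-2$, so the inequalities $e_{vj},e_{vi}<1/t$ read
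\[
b_{vj}<\frac{t+1}{t^2}<\frac12,\qquad b_{vi}<1-\frac1t.
\]
It follows that $\phi_{b_{vi}}(t)\ge2$, and then that $\phi_{b_{vj}}(\phi_{b_{vi}}(t))\ge2$. Applying the two maps in this order increases $w_v$ by at least one. The left side of \eqref{eq:excess} was nonnegative, so the new plan has total at least $t\lambda(B)+1$.
\end{proof}

\section{Open problems}\label{sec:open}

\begin{itemize}
\item The exact value of $\theta_t(K_s)$ is still unknown in general. The first case not settled by the results above is $\frac5{28}\le\theta_7(K_{13})\le\frac2{11}$. Let $t^*$ be the largest integer such that $\theta_t(K_s)=\theta^*_t(s)$ whenever $t\le t^*$ and $s>t$. Corollary~\ref{cor:exact} and the example in \cite{LRSS} give $6\le t^*\le15$. What is $t^*$?

\item Our proof of Theorem~\ref{thm:larget} does not aim at a good value of $t_0(\ell)$. What is the true order of $t_0(\ell)$? For fixed $\ell$ and large $t$, is $\theta_t(K_{qt+\ell})$ attained by joining the graph of Theorem~\ref{thm:larget} to $q-1$ Erd\H{o}s-Rogers graphs?

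\item Lemma~\ref{lem:polygon} is proved by compactness and gives no bound on $N$. An effective version would show how slowly $\alpha_t(G)$ may grow in Theorem~\ref{thm:main}.
\end{itemize}

\end{document}
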